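# Strong spin structures and strong orientation data always exist

Claude

*Autonomous unpublished manuscript*

**Abstract.** Joyce and Upmeier constructed square roots of the determinant line bundle, compatible with direct sums, on moduli spaces of unitary connections for the Dirac operator of a spin 6-manifold. We construct them for every antilinear self-adjoint elliptic operator in every dimension, and prove that the compatibility isomorphisms can always be chosen associative. The same proof gives strong orientation data for smooth odd-dimensional Calabi–Yau categories over $\mathbb C$, and hence an associative cohomological Hall algebra for every projective Calabi–Yau 3-fold. We also classify the gauge-theoretic square roots by quadratic forms on $K^1(X)$, and show that in general none is diffeomorphism invariant.

## 1. Introduction

Let $X$ be a closed connected manifold and $D:\Gamma(F_0)\to\Gamma(F_1)$ a complex elliptic operator. Assume that $D$ is *antilinear self-adjoint*, that is, $F_1=\bar F_0$ and $D^*=\bar D$. For Hermitian bundles with connection, let $L(E,E')$ be the determinant line of $D$ twisted by $\bar E\otimes E'$, and put $K(E)=L(E,E)$. A *spin structure* on the moduli stack $\mathcal B_P$ of connections on a $\mathrm U(m)$-bundle $P$ is an isomorphism class of square roots $J$ of $K$ [JU1].

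There is a natural isomorphism
$$K(E)\otimes K(E')\otimes L(E,E')^{\otimes2}\cong K(E\oplus E').$$
A system of square roots, one for each $P$, is *compatible* if this isomorphism has a square root
$$\xi:J(E)\otimes J(E')\otimes L(E,E')\longrightarrow J(E\oplus E').$$
The pair $(J,\xi)$ is *strong* if $\xi$ is associative.

The same definitions apply to an odd-dimensional Calabi–Yau category, with $L(E,E')=\det R\mathrm{Hom}(E,E')$. There one speaks of *orientation data* [KS] and *strong orientation data* [JU2, KPS]. As in [KPS], determinant lines are $\mathbb Z/2$-graded and obey the Koszul rule. Proposition 4.3 shows that existence does not depend on sign conventions.

### Previous results

- Nekrasov and Okounkov [NO, §6] proved that square roots exist in the Calabi–Yau setting, with no compatibility statement. Kontsevich and Soibelman [KS, §5.2] noted that there is canonical orientation data in dimensions $1\bmod 4$.
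- Joyce and Upmeier [JU1, Thm. 5.6] reduced the existence of compatible systems, for first-order $D$, to an orientation problem on $X\times S^1$. They applied this to the Dirac operator of a spin 6-manifold [JU1, Thm. 5.12].
- In [JU2] they deduced orientation data for Calabi–Yau 3-folds that are projective or have a smooth spin projective compactification. They introduced strong orientation data, identified an obstruction to it in group cohomology, and left its existence open.
- Kinjo, Park and Safronov [KPS] constructed cohomological Hall algebras assuming strong orientation data; see also Descombes [De]. They produced such data for deformed Calabi–Yau completions and for local systems on closed spin 3-manifolds. For compact Calabi–Yau 3-folds they obtained associativity only up to sign. The existence question is still mentioned as open in October 2026 [Ka, §1.5].

### New results

**Theorem A.** *Let $D$ be an antilinear self-adjoint elliptic operator of any order on a closed connected manifold $X$ of any dimension. Then compatible systems of spin structures exist, and every one of them can be made strong. For fixed graded $J$, the associative $\xi$ modulo automorphisms of $J$ form a torsor over the group cohomology $H^2(K^0(X);\mathbb F_2)$.*

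**Theorem B.** *Strong pairs $(J,\xi)$ exist, and every compatible $J$ extends to one, on the following moduli stacks.*

1. *Compactly supported perfect complexes on a smooth quasi-projective complex variety $Y$ of odd dimension with a square root $K_Y^{1/2}$. Here $L(E,E')=\det R\mathrm{Hom}(E,E'\otimes K_Y^{1/2})$.*
2. *The Toën–Vaquié stack [TV] of a smooth dg category over $\mathbb C$ with a left Calabi–Yau structure of odd dimension.*
3. *Any substack of these that contains $0$ and is closed under direct sums.*

*In particular, every smooth quasi-projective Calabi–Yau 3-fold has strong orientation data.*

**Corollary C.** *The hypothesis that strong orientation data exists can be removed from the construction of cohomological Hall algebras in [KPS]. In particular, every smooth projective Calabi–Yau 3-fold has an associative cohomological Hall algebra.*

For $\gamma,\gamma'\in K^1(X)$, regarded as loops of bundles on $X$, let $\omega(\gamma,\gamma')$ be the degree of $L$ on the resulting torus.

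**Theorem D.** *In Theorem A, compatible systems correspond canonically and bijectively to functions $q:K^1(X)\to\mathbb F_2$ with*
$$q(\gamma+\gamma')=q(\gamma)+q(\gamma')+\omega(\gamma,\gamma').$$
*Suppose $X=X_0\#(S^3\times S^3)\#(S^3\times S^3)$ is a spin 6-manifold and $D$ is its positive Dirac operator. Then no choice of compatible system is both continuous in the metric and natural under spin diffeomorphisms.*

Thus the choice in Theorem A cannot be avoided, and the word "canonical" in [JU1, Thm. 5.12] needs correcting (Remark 6.1).

The main point of the paper is associativity. The symmetry of Serre duality makes the product of local square roots braided. A hexagon identity then forces the obstruction to vanish on Pontryagin products, and these span the third mod 2 homology of any commutative monoid. The cocycle description of braidings is due to Eilenberg–Mac Lane and Joyal–Street (see [JS]). Lemma 3.1 is a form of the argument of [NO].

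## 2. A general theorem

### 2.1. Prestacks

Let $\mathcal T$ be one of two categories:

- nonempty connected separable metrizable absolute neighbourhood retracts;
- nonempty connected reduced affine $\mathbb C$-schemes of finite type.

A *prestack* is a pseudofunctor $M$ from $\mathcal T^{\rm op}$ to groupoids. A line bundle or double cover on $M$ assigns one on $T$ to each $E\in M(T)$, compatibly with isomorphisms and pullback. Let $|M|$ be the homotopy colimit, over pairs $(T,E)$, of the spaces $T$, respectively $T(\mathbb C)$. By the (co)homology of $M$ we mean that of $|M|$. We use two standard facts.

**(P1)** $|M\times M'|\simeq|M|\times|M'|$. The prestack $M$ is the disjoint union of its components $M_a$, $a\in\pi_0|M|$, and each $M_a(\mathrm{pt})$ is nonempty.

**(P2)** Double covers of $M$ are equivalent to double covers of $|M|$. A line bundle on $M$ has a square root if and only if its first Chern class vanishes in $H^2(M;\mathbb F_2)$.

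The product formula holds because realization preserves finite products in $\mathcal T$. Fact (P2) follows from the Kummer sequence and the comparison of sheaf (respectively étale [SGA4, XVI.4]) cohomology with singular cohomology. This comparison is a quasi-isomorphism natural in $T$, so it passes to the limit over $(T,E)$.

We also use an elementary fact.

**(P3)** An alternating biadditive form $B\times B\to\mathbb F_2$ on an abelian group equals $\tau+\tau^t$ for some biadditive $\tau$. To see this, order a basis of $B/2B$ and take the upper triangular part.

### 2.2. Pairings and roots

From now on line bundles carry a parity, isomorphisms preserve it, and tensor factors are reordered by the Koszul rule. In particular, unordered finite tensor products make sense.

Let $(M,\oplus)$ be a symmetric monoidal prestack. Let $N=\pi_0|M|$, a commutative monoid, and let $A$ be its group completion.

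**Definition 2.1.** A *symmetric pairing* on $M$ consists of the following data.

1. An antisymmetric biadditive map $\chi:N\times N\to\mathbb Z$.
2. A biadditive line bundle $L$ on $M\times M$ of parity $\chi$. This means that $L$ is a symmetric monoidal functor in each variable, and that the two ways of expanding $L(E_1\oplus E_2,E_3\oplus E_4)$ agree.
3. A natural isomorphism $s_{E,E'}:L(E,E')\to L(E',E)$, compatible with biadditivity, such that for some constant $e\in\mathbb C^*$,
$$s_{E',E}\circ s_{E,E'}=e^{\chi(E,E')}.\tag{1}$$

Given $E_1,\dots,E_n$, write $L_{ij}$, $s_{ij}$, $\chi_{ij}$ for the values at $(E_i,E_j)$. Put $K(E)=L(E,E)$, an even line bundle. Biadditivity gives
$$K(E_1\oplus\dots\oplus E_n)\cong\bigotimes_{i,j}L_{ij},\tag{2}$$
compatibly with reordering and rebracketing the sum.

A *root* at $E$ is a line bundle $J$, of either parity, with an isomorphism $\iota:J\otimes J\to K(E)$. Here $E$ may be any morphism from a prestack to $M$. Isomorphisms of roots must respect $\iota$.

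For two roots $J,J'$ of the same parity, $\mathrm{Iso}(J,J')$ is a double cover, and $J'$ is the twist of $J$ by it. In particular, two isomorphisms between the same roots differ by a locally constant sign.

Given roots $J_i$ at $E_i$, define a root at $E_1\oplus E_2$ by
$$J_1*J_2=J_1\otimes J_2\otimes L_{12},$$
with structure map
$$(J_1*J_2)^{\otimes2}\cong J_1^{\otimes2}\otimes J_2^{\otimes2}\otimes L_{12}\otimes L_{12}\xrightarrow{\ \iota_1\otimes\iota_2\otimes1\otimes s_{12}\ }L_{11}\otimes L_{22}\otimes L_{12}\otimes L_{21}.$$
This product commutes with twisting either factor by a double cover. It also allows cancellation. Given a root $J_2$ at $E_2$ and a root $J$ at $E_1\oplus E_2$, there is a root $J_1$ with $J_1*J_2\cong J$, unique up to isomorphism, namely $J\otimes(J_2\otimes L_{12})^{-1}$.

**Lemma 2.2.** *There are natural isomorphisms of roots*
$$\alpha:(J_1*J_2)*J_3\to J_1*(J_2*J_3),\qquad \beta:J_1*J_2\to J_2*J_1,$$
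*lying over the associativity and commutativity constraints of $\oplus$. They satisfy the pentagon identity and both hexagon identities.*

*Proof.* Biadditivity identifies every bracketing of $J_1*\dots*J_n$ with
$$\bigotimes_iJ_i\otimes\bigotimes_{i<j}L_{ij}.\tag{3}$$
Since $s$ is biadditive, the structure map from the square of (3) to (2) is the same for every bracketing. It applies $\iota_i$ to the two copies of $J_i$, and $1\otimes s_{ij}$ to the two copies of $L_{ij}$. Let $\alpha$ be the identity of (3) for $n=3$. The case $n=4$ gives the pentagon.

Choose $v\in\mathbb C^*$ with $v^2e=-1$, and put
$$t_{12}=v^{\chi_{12}}s_{12}:L_{12}\to L_{21}.$$
Let $\beta$ be the Koszul swap of $J_1$ and $J_2$, tensored with $t_{12}$.

We check that $\beta$ is an isomorphism of roots. Let $x$ be a local generator of $L_{12}$ and write $\chi=\chi_{12}$. Apply $t_{12}\otimes t_{12}$, then $1\otimes s_{21}$, then the Koszul swap $L_{21}\otimes L_{12}\to L_{12}\otimes L_{21}$. By (1),
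$$x\otimes x\longmapsto v^{2\chi}\,sx\otimes sx\longmapsto(v^2e)^\chi\,sx\otimes x\longmapsto(-v^2e)^\chi\,x\otimes sx.$$
The result is $x\otimes sx=(1\otimes s_{12})(x\otimes x)$, as required.

Because $\chi$ is integer valued and biadditive, $t$ is biadditive. So in terms of (3), moving $J_1$ past $J_2*J_3$ applies $t_{12}\otimes t_{13}$ and fixes the other factors. This equals the result of moving $J_1$ past $J_2$ and then past $J_3$, which is the first hexagon. Likewise, both sides of the second hexagon equal $t_{13}\otimes t_{23}$. ∎

A root $J$ on $M$ is *compatible* if there is an isomorphism of roots $\xi_{1,2}:J(E_1)*J(E_2)\to J(E_1\oplus E_2)$ on $M\times M$. We call $\xi$ *associative* if
$$\xi_{1,23}\circ(1*\xi_{2,3})\circ\alpha=\xi_{12,3}\circ(\xi_{1,2}*1).$$
Here and below we suppress the isomorphisms obtained by applying $J$ to the constraints of $\oplus$.

A *parity function* is a map $p:N\to\mathbb F_2$ with $p(a+b)=p(a)+p(b)+\chi(a,b)$. One always exists: extend $\chi$ to $A$, write $\chi\equiv\tau+\tau^t\pmod 2$ by (P3), and take $p(a)=\tau(a,a)$.

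**Theorem 2.3.** *Let $M$ carry a symmetric pairing, and let $p$ be a parity function.*

*(a) There is a compatible root of parity $p$.*

*(b) Every compatible root $J$ admits an associative $\xi$. These $\xi$, modulo $\mathrm{Aut}(J)$, form a torsor over $H^2(A;\mathbb F_2)$.*

*(c) For associative $\xi$ we have $\xi_{2,1}\circ\beta=(-1)^{k(a,b)}\xi_{1,2}$ on $M_a\times M_b$, with $k$ biadditive. If $\chi=0$, then $p$, $J$ and an associative $\xi$ can be chosen with $k=0$.*

## 3. Compatible roots exist

**Lemma 3.1.** *The line bundle $K$ has a square root on each $M_a$.*

*Proof.* Let $Z=|M_a|$ and $H=H_1(Z;\mathbb Z)$. The space $Z\wedge Z$ is simply connected with $H_2=H\otimes H$. Hence, naturally in the coefficient group $G$,
$$H^2(Z\times Z;G)=H^2(Z;G)\oplus H^2(Z;G)\oplus\mathrm{Hom}(H\otimes H,G).$$
The swap $\mathrm{sw}$ exchanges the first two summands and acts on the third by $B\mapsto-B^t$.

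Since $L\cong\mathrm{sw}^*L$, we have $c_1(L)=(u,u,B)$ with $B=-B^t$. As $B$ is integer valued, it is alternating. By (P3), $B\equiv\tau+\tau^t\pmod 2$. Therefore
$$c_1(L)\equiv w+\mathrm{sw}^*w\pmod2,\qquad w=(u,0,\tau).$$
Restricting to the diagonal gives $c_1(K)\equiv0\pmod 2$. Now apply (P2). ∎

*Proof of Theorem 2.3(a).* Let $R_a$ be the set of isomorphism classes of roots of parity $p(a)$ on $M_a$. A square root may be given either parity, so $R_a$ is nonempty by Lemma 3.1. It is a torsor over the profinite group
$$H^1(M_a;\mathbb F_2)=\mathrm{Hom}(H_1(M_a;\mathbb Z),\mathbb F_2),$$
and so it is a compact Hausdorff space.

Let $E'\in M_b(\mathrm{pt})$, and let $J_{E'}$ be the root of parity $p(b)$ at $E'$, which is unique up to isomorphism. By cancellation, define
$$\rho_b:R_{a+b}\to R_a\qquad\text{by}\qquad\rho_b(J)*J_{E'}\cong(-\oplus E')^*J.$$
This map is affine over the continuous homomorphism $(-\oplus E')^*$ on $H^1$, so it is continuous.

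It does not depend on $E'$. Indeed, fix roots $J_a,J_b$ on $M_a,M_b$ of parities $p(a),p(b)$. Then $\rho_b(J)$ is the twist of $J_a$ by the restriction of $\mathrm{Iso}(J_a*J_b,\oplus^*J)$ to $M_a\times\{E'\}$. The class of this restriction is independent of $E'$ because $M_b$ is connected.

The isomorphism $\alpha$ gives $\rho_b\rho_c=\rho_{b+c}$. The map $\rho_0$ is an idempotent translation, hence the identity.

Consider the category with objects $a\in N$ and one arrow $a\to a+b$ for each $b\in N$. It is filtered. Any two objects map to their sum. Two parallel arrows $b,b':a\to a'$ become equal after composition with the arrow $a:a'\to a'+a$, since $b+a=a'=b'+a$.

A cofiltered limit of nonempty compact Hausdorff spaces is nonempty. So there are roots $J_a\in R_a$ with $\rho_b(J_{a+b})=J_a$ for all $a,b$.

The double cover $Q_{a,b}=\mathrm{Iso}(J_a*J_b,\oplus^*J_{a+b})$ is therefore trivial on $M_a\times\{\mathrm{pt}\}$. The braiding gives $Q_{a,b}\cong\mathrm{sw}^*Q_{b,a}$, so it is also trivial on $\{\mathrm{pt}\}\times M_b$. Since
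$$H^1(M_a\times M_b;\mathbb F_2)=H^1(M_a;\mathbb F_2)\oplus H^1(M_b;\mathbb F_2),$$
it is trivial. Sections of the $Q_{a,b}$ give $\xi$. ∎

## 4. Associativity

Let $H_*(N)$ be the homology of the bar complex of $N$ with coefficients in $\mathbb F_2$. Since $N$ is commutative, it carries the Pontryagin product, given on chains by shuffles. In particular,
$$[a]\cdot[b|c]=[a|b|c]+[b|a|c]+[b|c|a].\tag{4}$$

**Lemma 4.1.** *For every commutative monoid $N$ with group completion $A$, the map $H_*(N)\to H_*(A)$ is a ring isomorphism, and $H_3(N)=H_1(N)\cdot H_2(N)$.*

*Proof.* We have $H_*(N)=\mathrm{Tor}_*^{\mathbb F_2[N]}(\mathbb F_2,\mathbb F_2)$. The ring $\mathbb F_2[A]$ is the localization of $\mathbb F_2[N]$ at $N$, and $N$ acts as the identity on these Tor groups. Since Tor commutes with localization, the first claim follows.

It remains to show that $H_3(A)=H_1(A)\cdot H_2(A)$. Homology commutes with filtered colimits, so we may assume $A$ is finitely generated. By the Künneth theorem we may then assume $A$ is cyclic. If $A$ is infinite or of odd order, then $H_3(A)=0$.

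Let $A=\mathbb Z/n$ with $n$ even, so that $H_3(A)=\mathbb F_2$. The chain $y=\sum_{j=0}^{n-1}[j|1]$ is a cycle. In (4) the last two terms cancel, giving
$$[1]\cdot y=\sum_{j=0}^{n-1}[1|j|1].$$
The cocycle $(i,j,l)\mapsto i\lfloor(j+l)/n\rfloor \bmod 2$, for $0\le i,j,l<n$, takes the value $1$ on this cycle. So $[1]\cdot y$ generates $H_3(A)$. ∎

*Proof of Theorem 2.3(b).* Choose any $\xi$. Isomorphisms between the same roots differ by locally constant signs. By (P1) there are therefore functions $h:N^3\to\mathbb F_2$ and $k:N^2\to\mathbb F_2$ with
$$\xi_{1,23}\circ(1*\xi_{2,3})\circ\alpha=(-1)^{h}\,\xi_{12,3}\circ(\xi_{1,2}*1),\qquad \xi_{2,1}\circ\beta=(-1)^k\,\xi_{1,2}.$$

Use $\xi$ to identify each vertex of the pentagon and hexagons of Lemma 2.2 with $J$ of the corresponding direct sum. By naturality of $\xi$, each edge becomes $J$ of the corresponding constraint of $\oplus$, times a sign given by $h$ or $k$. The same diagrams commute for $\oplus$, so the signs around each diagram cancel. This gives $\delta h=0$ and
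$$h(a,b,c)+h(b,a,c)+h(b,c,a)=k(a,b)+k(a,c)+k(a,b+c),\tag{5}$$
$$h(a,b,c)+h(a,c,b)+h(c,a,b)=k(a,c)+k(b,c)+k(a+b,c).\tag{6}$$

By (4) and (5), for every $a\in N$ and every 2-cycle $y$,
$$\langle h,[a]\cdot y\rangle=\langle\delta(k(a,-)),y\rangle=0.$$
By Lemma 4.1, $h$ vanishes on all of $H_3(N)$. Since the coefficients form a field, $h=\delta f$ for some $f:N^2\to\mathbb F_2$.

Replacing $\xi$ by $(-1)^f\xi$ changes $h$ by $\delta f$ and $k$ by $f+f^t$. So we obtain an associative $\xi$.

Any two associative choices differ by a 2-cocycle. Automorphisms of $J$ are functions $N\to\{\pm1\}$, and they change $\xi$ by coboundaries. The quotient is thus a torsor over $H^2(N;\mathbb F_2)=H^2(A;\mathbb F_2)$. ∎

*Proof of Theorem 2.3(c).* When $h=0$, equations (5) and (6) say that $k$ is biadditive.

Suppose $\chi=0$, and start with a strong pair of parity $0$. Now $\beta^2=1$, so $k$ is symmetric and $p(a):=k(a,a)$ is additive. Give $J$ the new parity $p$. Since $L$ is even, this leaves $\alpha$ unchanged. It multiplies both $\beta$ and the structure map of $J_1*J_2$ by $(-1)^{p(a)p(b)}$.

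Let $P(a)\in\{0,1\}$ lift $p(a)$. The function
$$P(a)P(b)=\tfrac12\big(P(a)+P(b)-P(a+b)\big)$$
is an integral 2-cocycle. Hence $\xi'=(\sqrt{-1})^{P(a)P(b)}\xi$ is an associative isomorphism for the regraded roots. Its commutator $k'(a,b)=k(a,b)+p(a)p(b)$ is alternating. Write $k'=\tau+\tau^t$ by (P3). A biadditive $\tau$ is a 2-cocycle, so $(-1)^\tau\xi'$ is associative and has commutator zero. ∎

**Remark 4.2.** Condition (1) cannot be dropped. Take $M=(\mathbb Z/2)^2$, $\chi=0$, $L$ trivial and $s_{a,b}=(-1)^{a_1b_2}$. For even roots, $[h]$ is then the Bockstein of $x_1x_2\in H^2((\mathbb Z/2)^2;\mathbb F_2)$, which is nonzero.

Conventions for determinants of duals and shifts vary by universal constants. Define a *change of conventions* to be a pair of modifications:

- multiply the structure map of $J_1*J_2$ by a $\mathbb C^*$-valued function of $(p_1,p_2,\chi_{12})$, where $p_i$ is the parity of $J_i$;
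- multiply $\alpha$ by a $\mathbb C^*$-valued function of $(p_1,p_2,p_3,\chi_{12},\chi_{13},\chi_{23})$.

We require that, identically in these variables, $\alpha$ remains an isomorphism of roots and satisfies the pentagon.

**Proposition 4.3.** *Choose $p$ to factor through $A'=A/\ker\chi$, which is possible by (P3). After any change of conventions, every compatible root of parity $p$ still admits an associative $\xi$.*

*Proof.* Absorb a square root of the first function into $\xi$. What remains is to multiply $\alpha$ by $(-1)^w$, where $w$ is a function of the $p_i$ and $\chi_{ij}$. By the pentagon, $w$ defines a 3-cocycle on every abelian group equipped with $\chi$ and $p$. It suffices to show that its class vanishes on $A'$.

The group $A'$ is torsion free, so $H_3(A')$ is spanned by products $[a]\cdot[b]\cdot[c]$. The value $W(a,b,c)$ of $w$ on such a product is trilinear and alternating. It depends only on the parities and pairings of $a,b,c$.

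Pull back to $\mathbb Z^3$. An alternating form on $\mathbb Z^3$ has a primitive null vector, so after a change of basis we may assume $\chi(a,b)=\chi(a,c)=0$. Embed $\mathbb Z^3$ in a lattice with basis $a',a'',b,c$ by $a=a'+a''$. Extend $\chi$ and $p$ by making $a',a''$ orthogonal to $b,c$, with $p(a')=p(a'')=0$ and $\chi(a',a'')\equiv p(a)\pmod 2$. The triples $(a',b,c)$ and $(a'',b,c)$ have the same parities and pairings. Hence
$$W(a,b,c)=W(a',b,c)+W(a'',b,c)=0.\qquad∎$$

## 5. Proofs of Theorems A and B and Corollary C

Fix an odd integer $d$. For a perfect complex $V$ put $\mathbb DV=V^\vee[-d]$. Let $\eta:\mathrm{id}\to\mathbb D\mathbb D$ be the biduality isomorphism or its negative.

We use the graded determinant functor [KM]. Dualizing and shifting by one each invert the determinant, so there is an isomorphism
$$\theta_V:\det\mathbb DV\to\det V.$$
It is compatible with direct sums and base change. It is also natural: for a quasi-isomorphism $f:V\to V'$,
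$$\det f\circ\theta_V\circ\det\mathbb Df=\theta_{V'}.\tag{7}$$

**Lemma 5.1.** *Let $V(E,E')$ be a perfect complex depending naturally and biadditively on $E,E'\in M(T)$. Let $\sigma_{E,E'}:V(E,E')\to\mathbb DV(E',E)$ be natural biadditive quasi-isomorphisms. Suppose that $\sigma_{E',E}=\mathbb D(\sigma_{E,E'})\circ\eta$ whenever $T$ is a point. Then*
$$L=\det V,\qquad\chi=\operatorname{rank}V,\qquad s=\theta\circ\det\sigma$$
*define a symmetric pairing.*

*Proof.* The form $\chi$ is antisymmetric because $d$ is odd. Only (1) remains, and it can be checked at points. Put $U=V(E',E)$. Applying (7) to $f=\sigma_{E,E'}$ gives
$$s_{E,E'}\circ s_{E',E}=\theta_U\circ\theta_{\mathbb DU}\circ\det\eta_U=:\epsilon_U.$$

The scalar $\epsilon_U$ is defined for all perfect complexes $U$. It is invariant under quasi-isomorphism, multiplicative under direct sums, and compatible with base change. Over a point it therefore equals $\prod_ne_n^{\dim H^n(U)}$ for some constants $e_n$.

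Consider the family $\mathbb C\xrightarrow{x}\mathbb C$ in degrees $n,n+1$, with $x\in\mathbb C$. Here $\epsilon=1$ for $x\ne0$, so $e_ne_{n+1}=1$ by continuity. Thus $\epsilon_U=e_0^{\operatorname{rank}U}$. This is (1), with $E$ and $E'$ exchanged. ∎

*Proof of Theorem A.* Let $M(T)$ be the groupoid of continuous $T$-families of Hermitian bundles with connection on $X$. Its components are the stacks $\mathcal B_P$, and $A=K^0(X)$. The space of connections and the components of the gauge group are separable metrizable Fréchet manifolds, so they belong to $\mathcal T$. Roots on $M$ are therefore the same as gauge-equivariant roots on the spaces of connections.

For a Hermitian bundle $W$ with connection, let $D^W$ be the twisted operator, and put
$$D_W=\tfrac12\Big(D^W+\overline{(D^{\bar W})^*}\Big).$$
Then $D_W$ is additive in $W$ and satisfies $D_{\bar W}=\overline{D_W^*}$. It has the same principal symbol as $D^W$. Linear interpolation identifies the square roots of the two determinant lines, so we may work with $D_W$.

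Locally on $T$, choose $\lambda>0$ outside the spectrum of $D_W^*D_W$. Let $V^0_\lambda(W)$ and $V^1_\lambda(W)$ be the sums of the eigenspaces below $\lambda$ of $D_W^*D_W$ and $D_WD_W^*$. They form a complex of finite-rank bundles
$$V_\lambda(W)=\big[V^0_\lambda(W)\xrightarrow{D_W}V^1_\lambda(W)\big].$$
Increasing $\lambda$ gives quasi-isomorphisms, along which the determinants glue to $\det D_W$ [Q].

The bundle $V^1_\lambda(\bar W)$ is the complex conjugate of $V^0_\lambda(W)$. So integration over $X$ pairs $V_\lambda^i(W)$ perfectly and complex bilinearly with $V^{1-i}_\lambda(\bar W)$. Moreover,
$$\int_X(D_Wu)\,u'=\int_Xu\,(D_{\bar W}u').$$
Insert a minus sign in the pairing for $i=1$. The result is an isomorphism of complexes $V_\lambda(W)\to\mathbb DV_\lambda(\bar W)$, with $d=1$. The pairing is antisymmetric under $W\leftrightarrow\bar W$, and it is compatible with direct sums and with increasing $\lambda$.

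Take $W=\bar E\otimes E'$. Lemma 5.1 applies locally, and the resulting maps $s$ glue by (7). We obtain a symmetric pairing on $M$.

Since $\mathrm{Ad}(P)\otimes\mathbb C=\bar E\otimes E$, the line $K$ is that of [JU1]. The direct sum isomorphism of [JU1, §4.5] comes from the same identification of kernels with conjugate cokernels. It agrees with ours up to a positive function and locally constant factors. These have square roots, so the two notions of compatibility agree. Theorem 2.3 now gives Theorem A. ∎

*Proof of Theorem B.* Square roots and their isomorphisms are insensitive to nilpotent and derived structure. Line bundles form a 1-groupoid, so only the homotopy groupoids of families matter. We may therefore regard each moduli stack as a prestack on $\mathcal T$.

In case 1, let $d=\dim Y$, let $\pi:Y\times T\to T$ be the projection, and put
$$V(E,E')=R\pi_*R\mathcal Hom(E,E'\otimes K_Y^{1/2}).$$
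This complex is perfect because the supports are proper over $T$. Composition, trace and integration give a pairing $V(E,E')\otimes V(E',E)\to\mathcal O_T[-d]$. It is perfect by Grothendieck–Serre duality and graded symmetric by cyclicity of the trace.

In case 2, put $V(E,E')=R\mathrm{Hom}(E,E')$, which is perfect because the category is smooth. A left $d$-Calabi–Yau structure induces a right $d$-Calabi–Yau structure on pseudo-perfect modules, also in families ([BD1, Thm. 3.1], [BD2]). So there is a natural trace for which $(f,g)\mapsto\operatorname{tr}(gf)$ is a perfect pairing with values in $\mathcal O_T[-d]$. The trace factors through Hochschild homology, so the pairing is graded symmetric.

Case 3 is obtained by restricting these data. In all cases Lemma 5.1 and Theorem 2.3 apply. ∎

*Proof of Corollary C.* The first main theorem of [KPS] concerns a finite type stable dg category with a 3-Calabi–Yau structure, and an open substack $\mathfrak M$ of its moduli stack. The substack must contain $0$ and be closed under direct sums. Its classical truncation must be a quasi-separated, $\Theta$-reductive Artin stack with affine stabilizers, in which the inclusion of $0$ is a closed immersion.

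Given strong orientation data on $\mathfrak M$, that theorem provides an associative product
$$\mathcal H_a\otimes\mathcal H_b\to\mathcal H_{a+b}[\chi(a,b)],\qquad\mathcal H_a=H^\bullet(\mathfrak M_a,\varphi_{\mathfrak M_a}),$$
where $\varphi$ is the Donaldson–Thomas perverse sheaf. The cotangent complex of $\mathfrak M$ at $E$ is $R\mathrm{Hom}(E,E)^\vee[-1]$, so the canonical bundle is $K$. Theorem B and Proposition 4.3 supply the required data. For coherent sheaves on a projective Calabi–Yau 3-fold this was the only missing hypothesis, as explained in the introduction of [KPS]. ∎

## 6. Proof of Theorem D

**Classification.** Let $P$ be the trivial $\mathrm U(m)$-bundle with $2m\ge\dim X+2$, and base $\mathcal B_P$ at the trivial connection $E$. Then $\pi_1(\mathcal B_P)=[X,\mathrm U(m)]=K^1(X)$. By [JU1, Thm. 5.1], each spin structure on $\mathcal B_P$ extends uniquely to a compatible system. So it suffices to classify roots $J$ on $\mathcal B_P$.

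Let $s'$ be $s$ divided by the scalar $s_{E,E}=\pm1$. For a based loop $\gamma:[0,1]\to\mathcal B_P$, consider the line bundle $L(\gamma(x),\gamma(y))$ on the triangle $0\le y\le x\le1$.

Choose a nowhere zero section $u$ of $L(\gamma(x),E)$ with $u(0)=u(1)$. Use $u(x)$ on the edge $y=0$ and $s'u(y)$ on the edge $x=1$. These agree at the common corner, so they extend to a nowhere zero section on the triangle, uniquely up to homotopy. Its restriction to the diagonal is a trivialization $\kappa_\gamma$ of $\gamma^*K$ over the circle.

Multiplying $u$ by a function of winding number $n$ changes $\kappa_\gamma$ by winding number $2n$. We may therefore define $q_J(\gamma)=0$ if $\kappa_\gamma$ is the square of a section of $\gamma^*J$ over the circle, and $q_J(\gamma)=1$ otherwise. By continuity this depends only on the homotopy class of $\gamma$.

For a concatenation $\gamma\gamma'$, choose $u,u'$ with the same value at the base point. The triangle for $\gamma\gamma'$ is the union of the triangles for $\gamma$ and $\gamma'$ and a square carrying $L(\gamma'(x),\gamma(y))$. The two horizontal sides of the square carry $u'$, and the two vertical sides carry $s'u$. The obstruction to extending this section across the square is the degree of $L$ on the torus. So $\kappa_{\gamma\gamma'}$ differs from the concatenation of $\kappa_\gamma$ and $\kappa_{\gamma'}$ by winding number $\pm\omega(\gamma,\gamma')$. Hence
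$$q_J(\gamma\gamma')=q_J(\gamma)+q_J(\gamma')+\omega(\gamma,\gamma').$$

Twisting $J$ by a double cover adds the monodromy of that cover to $q_J$. Roots exist by Lemma 3.1. Thus $J\mapsto q_J$ is a map of torsors over $\mathrm{Hom}(K^1(X),\mathbb F_2)$, and so it is a bijection.

**Non-naturality.** Put $\Sigma=(S^3\times S^3)\#(S^3\times S^3)$ and $X=X_0\#\Sigma$. The space of metrics on $X$ is connected. So a continuous natural choice would give a function $q$ on $K^1(X)$ that is independent of the metric and invariant under spin diffeomorphisms.

Pull $q$ back along the collapse map $X\to\Sigma$ to $K^1(\Sigma)$. The Chern character identifies this group with $H^3(\Sigma;\mathbb Z)=\mathbb Z^4$. By the families index theorem, $\omega$ becomes the intersection form, up to sign.

Every element of $\mathrm{Sp}(4,\mathbb Z)$ is induced by an orientation-preserving diffeomorphism of $\Sigma$ [Kr]. After an isotopy, this diffeomorphism fixes a disc. It then extends by the identity to a spin diffeomorphism of $X$. So $q$ is $\mathrm{Sp}(4,\mathbb Z)$-invariant on $\mathbb Z^4$.

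Let $x$ be primitive and choose $y$ with $\omega(y,x)=1$. A transvection sends $y$ to $y+x$, so
$$q(y)=q(y+x)=q(y)+q(x)+1.$$
Thus $q(x)=1$ for every primitive $x$. But for two members $x_1,x_2$ of a symplectic basis with $\omega(x_1,x_2)=0$, the primitive vector $x_1+x_2$ has $q(x_1+x_2)=1+1=0$. This is a contradiction. ∎

By Wall's splitting theorem [W, Thm. 1], this applies to every closed simply connected spin 6-manifold with $b_3\ge4$, for example the quintic 3-fold.

**Remark 6.1.** The canonical choice in [JU1, Thm. 5.12] rests on [JU1, Prop. 5.11]. That proposition asserts that $X\times S^1$ has a flag structure $F$ for which
$$f(Z):=F(Z\times\{\theta=0\},\partial_\theta)$$
equals $1$ for every closed oriented immersed 3-manifold $Z$ in $X$.

Take $0<\theta_1<\theta_2$. Use the chain $Z_1\times[0,\theta_1]+Z_2\times[0,\theta_2]$ to compare $(Z_1\sqcup Z_2)\times\{0\}$ with $(Z_1\times\{\theta_1\})\sqcup(Z_2\times\{\theta_2\})$. The intersection number of [JU1, Def. 5.7] is $Z_1\cdot Z_2$ modulo 2. The axioms for a flag structure then give
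$$f(Z_1\sqcup Z_2)=(-1)^{Z_1\cdot Z_2}f(Z_1)f(Z_2).$$
So $f$ is a quadratic refinement of the intersection form, and it cannot be identically $1$ when $b_3(X)>0$. This agrees with Theorem D. Our proofs do not use flag structures, and neither does the proof of [JU1, Thm. 5.1]. The existence of compatible square roots asserted in [JU1, JU2] holds by Theorems A and B.
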